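# KPZ universality for random walks in space-time random environments

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nearest-neighbor random walk on $\mathbf Z$ whose jump probabilities are i.i.d. in space and time, uniformly elliptic, and not constant. We prove that at every atypical velocity in $(-1,1)$, the logarithm of the quenched transition probability has GUE Tracy–Widom fluctuations, and its spatial profile converges to the parabolic Airy$_2$ process. The size of the fluctuations is $n^{1/3}$ times a slowly varying function. We assume no integrability, no smallness of the disorder, and no curvature of the rate function.

## 1 Introduction

Let $(\omega_{n,x})_{n,x\in\mathbf Z}$ be i.i.d. under a probability measure $\mathbf P$. We assume that these variables take values in $[\kappa,1-\kappa]$ for some $\kappa>0$ and are not almost surely constant. Given $\omega$, let $S$ be the Markov chain with $S_0=0$ and
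$$P^\omega(S_{n+1}=x+1\mid S_n=x)=\omega_{n,x}=1-P^\omega(S_{n+1}=x-1\mid S_n=x).$$
After averaging over $\omega$, this is a simple random walk with velocity $u_0=2\mathbf E\omega_{0,0}-1$. We study the quenched density
$$p(n,y)=P^\omega(S_n=y),$$
where $y$ is rounded to an integer with the parity of $n$. For $|u|<1$ we have $p(n,un)=e^{-nI(u)+o(n)}$, with $I$ the quenched rate function. Our result identifies the random correction. Let $\mathcal A_2$ denote the Airy$_2$ process.

**Theorem 1.1.** *Let $u\in(-1,1)\setminus\{u_0\}$. Then $I$ is differentiable at $u$, and there are sequences $a_n=n^{1/3}L(n)$, with $L$ slowly varying, and $b_n\asymp a_n^2$, such that*
$$\frac{\log p(n,un+b_nx)+nI(u)+I'(u)b_nx}{a_n}\ \Longrightarrow\ \mathcal A_2(x)-x^2 \tag{1.1}$$
*in law, locally uniformly in $x$. In particular, $(\log p(n,un)+nI(u))/a_n$ converges to the GUE Tracy–Widom distribution.*

Thus the exponents are $1/3$ and $2/3$ for every environment law as above and every such velocity. If $I$ has a finite positive second derivative at $u$, the proof gives $a_n\asymp n^{1/3}$. We do not prove that $L$ converges, although this is expected.

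The behavior of $p$ near the typical position is well understood. There $p$ is a Gaussian density times a stationary random field. This was shown for walks in [BMP], and in the whole diffusive bulk for stochastic flows by Dunlap and Gu [DG]. At distance $n^{3/4}$ from the typical position, $\log p$ converges to the KPZ equation for general environments [DDP, P].

Dunlap and Gu name the large-deviations regime, where the KPZ fixed point should appear, as one motivation for their work. In that regime, Tracy–Widom limits have been obtained from exact formulas. Barraquand and Corwin [BC] found the first one, for Beta-distributed $\omega$. See [K, OPR, TLD] for extensions, [BRS] for the wandering exponent, and [BR] for sticky Brownian motions. For general laws the limit is stated as a conjecture in [GRSZ], which proves a version within distance $n^a$, $a<3/7$, of the edge of the cone. KPZ-scale fluctuation bounds for a class of models extending the solvable polymers are given in [A1]. To our knowledge, no Tracy–Widom limit was known at a fixed velocity for a non-integrable environment.

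### 1.1 Proof strategy

The starting point is an exact identity, Proposition 2.1, which expresses the translation invariance of the environment. It is a Stein equation for the free energy. Its kernel is bounded and is carried by the first meeting point of two polymers. The model for it is the Gaussian integration by parts of Gu and Quastel [GQ] for the KPZ equation, where the kernel is constant. In place of Gaussian calculus we use Green's formula. A Green's formula argument for last-passage percolation appears in the appendix of [A2].

In Section 3 we deduce moment bounds, show that the curvature of the limiting free energy is a doubling measure, and extract subsequential scaling limits.

In Section 4 we show that the Stein kernel decouples from the scaling limit, so that the stationary solution is a Brownian motion. To do this, we insert near the meeting point a structure that erases the memory of both polymers. The control of bad scales follows an idea of Kesten [Ke].

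In Section 5, Brownian invariance forces the limiting curvature to be constant, through a tilting identity of the kind used in [EJS]. We then replace our limit by the directed landscape, one thin time slab after another. Integrable input is used only in this last step, through known properties of the directed landscape and the Airy line ensemble.

## 2 Setup and preliminaries

Positive constants $c,C$ may change from line to line, including in exponents. They depend on the law of $\omega$ and on a compact range of tilts $\theta$. By reflection we may assume $u>u_0$.

### 2.1 Polymer measures

Record the walk by its numbers $(x,t)$ of right and left steps. From $v=(x,t)$ it moves to $(x+1,t)$ with probability $\omega_v$, and otherwise to $(x,t+1)$. From now on, time means the row index $t$. Let $X_t$ be the site at which the walk enters row $t$. Let $P_{s,t}(x,y)$ be its quenched kernel, and put $T_{s,t}(x,y)=\sum_{y'\ge y}P_{s,t}(x,y')$.

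Realize all walks by placing one arrow at each vertex. This shows that $T$ is nondecreasing in $x$ and in each $\omega_v$. Also, as $s$ decreases, the left end of the set of starting points that lead to $X_t\ge y$ performs the same type of walk, rotated by $\pi$. So the fields $T_{s,t}(x,y)$ and $T_{-t,-s}(-y,-x)$ have the same law.

Let $K$ be $P$ or $T$, and let $x<x'$. Switching paths at a crossing shows that $\varrho(y)=K(x',y)/K(x,y)$ is nondecreasing. Hence, for $g>0$,
$$\begin{aligned}Kg(x')/Kg(x)&\ge\varrho(y)/2&&\text{if half the mass of }K(x,\cdot)g\text{ lies in }[y,\infty),\\ Kg(x')/Kg(x)&\le2\varrho(y)&&\text{if half the mass of }K(x',\cdot)g\text{ lies in }(-\infty,y].\end{aligned}\tag{2.1}$$

Let $0<\theta<\theta_c:=-\mathbf E\log\omega_v$. Our terminal data $g$ on row $N$ will be either $e^{\theta x}$, or bounded and positive with $1\le g(x+1)/g(x)\le1/\kappa$. The function $f(\cdot,t)=P_{t,N}g$ satisfies
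$$f(x,t)=\omega_{x,t}f(x+1,t)+(1-\omega_{x,t})f(x,t+1),\qquad 1\le\frac{f(x+1,t)}{f(x,t)}\le\frac1\kappa.\tag{2.2}$$
Given a finitely supported weight $b\ge0$, the *polymer* with data $(b,g)$ is the walk reweighted by $b(X_0)g(X_N)$. It steps right from $v=(x,t)$ with probability $\pi_v=\omega_vf(x+1,t)/f(x,t)\ge\omega_v$. Different polymers are independent given $\omega$. They *meet* if they share a vertex.

Put $h_N^\theta(x)=\log E_x^\omega e^{\theta(X_N-x)}$. It has a finite exponential moment, since $\mathbf E(e^\theta\omega_v)^\epsilon<1$ for small $\epsilon$. By Jensen's inequality its mean is superadditive, so
$$\lambda(\theta)=\lim_N N^{-1}\mathbf Eh_N^\theta=\sup_NN^{-1}\mathbf Eh^\theta_N$$
exists. It is finite and convex. With $v_0=\mathbf E\omega_v/(1-\mathbf E\omega_v)$, we have $\lambda(\theta)\ge\mathbf Eh_1^\theta>\theta v_0$, and $\mathbf Eh_1^\theta\to\infty$ as $\theta\uparrow\theta_c$. The annealed bound gives $\lambda'(0+)=v_0$. Thus every $v>v_0$ is a slope of $\lambda$ at some $\theta\in(0,\theta_c)$. We write
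$$Y_N^\theta(x)=h_N^\theta(x)-N\lambda(\theta),\qquad\varpi_\theta(\delta)=\lambda(\theta+\delta)+\lambda(\theta-\delta)-2\lambda(\theta).$$
Note that $\varpi_{\theta'}(\delta')\le\varpi_\theta(\delta)$ if $|\theta-\theta'|+\delta'\le\delta$.

### 2.2 The translation identity

Consider polymers started at $x_1<\dots<x_k$, all with $g=e^{\theta x}$. For $v=(y,t)$ let $r(v)=e^{-\theta}f(y+1,t)/f(y,t)$, and let $\Delta_v$ be the triangle with vertices $(1,1)$, $(1,r(v))$, $(r(v),r(v))$. For $(p,q)\in\Delta_v$, let $\zeta_j$ be the mean, under polymer $j$, of the variable equal to

- $1$ if the path leaves row $t$ to the left of $y$,
- $p$ if it enters $v$ from the left,
- $q$ if $X_t=y$,
- $r(X_t,t)$ if $X_t>y$.

All these numbers lie in $[\kappa,1/\kappa]$. Let $\mu_{jk}(v)$ be the probability that polymers $j$ and $k$ first meet at $v$. Summing over rows $0\le t<N$, set $M(x_j,x_k)=\sum_v\mu_{jk}(v)$ and
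$$\Gamma(x_j,x_k)=2\sum_v\mu_{jk}(v)\iint_{\Delta_v}\frac{dp\,dq}{\zeta_j\zeta_k}\ \le\ CM(x_j,x_k).\tag{2.3}$$

In the next proposition $\Phi$ is smooth, and $\|\cdot\|$ is the supremum over a ball of radius $C$ around $H$. We assume that this supremum is square integrable for $\Phi$ and its first two derivatives.

**Proposition 2.1.** *(a) Let $H=(Y^\theta_N(x_j))_{j\le k}$, and let $H^+$ be the same vector with $x_k+1$ in place of $x_k$. Then*
$$\mathbf E\Phi(H^+)-\mathbf E\Phi(H)=-\sum_{j<k}\mathbf E\sum_v\mu_{jk}(v)\iint_{\Delta_v}\partial_j\partial_k\Phi(H+\log\zeta)\,\frac{dp\,dq}{\zeta_j\zeta_k}.\tag{2.4}$$

*(b) For general data, let $H_j=\log b_jP_{0,N}g_j$. Obtain $H_k^+$ by shifting $b_k$ one site right, and $H_k^-$ by shifting $g_k$ one site left. Let $m_j$ be the probability that polymer $j$ does not stay strictly to the left of polymer $k$, with $m_k=1$. Then*
$$\big|\mathbf E[\Phi(H)(H_k^+-H_k^-)]\big|\le C\sum_j\mathbf E\big[m_j\|\partial_j\Phi\|\big].\tag{2.5}$$

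*Proof.* We treat $b$ and $f$ as vectors in $\mathbf R^k$ and multiply coordinatewise. Put $\tilde f(x,t)=e^{-\theta}f(x+1,t)$ and $b(\cdot,t)=bP_{0,t}$. For each $t$, the vector of partition functions is $Z=\sum_xb(x,t)f(x,t)$. In this sum replace $f$ by $\tilde f$ one site at a time, from right to left, interpolating linearly. This traces a polygonal path $\mathcal C_t$.

Use the coordinates $h=\log Z$, up to additive constants. Let $\alpha=\partial_k\Phi\,dh_k$ in case (a), and $\alpha=\Phi\,dh_k$ in case (b). We compare the integrals of $\alpha$ over $\mathcal C_t$ and $\mathcal C_{t+1}$. All sums below converge absolutely in $L^1$, because by (2.2) a segment attached to $v$ has $h_k$-length at most $C$ times the probability that polymer $k$ visits $v$.

Drop $t$ from the notation, and write $g=f(\cdot,t+1)$ and $\tilde g=\tilde f(\cdot,t+1)$. Let $G(y)=b(y)+\omega_{y-1}G(y-1)$, so that $b'=b(\cdot,t+1)=(1-\omega)G$. Define
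$$Z_y(p,q)=\sum_{x<y}b'(x)g(x)+\omega_{y-1}G(y-1)p+b(y)q+\sum_{x>y}b(x)\tilde f(x).$$
Let $[s\to s']_y$ be the integral of $\alpha$ along the segment from $Z_y(s,s)$ to $Z_y(s',s')$. Put
$$u_y=\omega_y\tilde f(y+1)+(1-\omega_y)g(y),\qquad u_y'=\omega_y\tilde f(y+1)+(1-\omega_y)\tilde g(y).$$

The side of $\mathcal C_t$ at $y$ is $Z_y(f(y),q)$, with $q$ going from $f(y)$ to $\tilde f(y)$. Close it to a triangle by moving $p$ in the same way and returning along $p=q$. Denote the integral around this triangle by $\oint_y$. We have $Z_y(p,\tilde f(y))=Z_{y-1}(s,s)$ for $s=\omega_{y-1}p+(1-\omega_{y-1})g(y-1)$. Therefore
$$\int_{\mathcal C_t}\alpha=\sum_y\oint_y+\sum_y\big([f(y)\to\tilde f(y)]_y+[u_y\to f(y)]_y\big).$$

In the side of $\mathcal C_{t+1}$ at $y$, replace $\omega_x$ by $\omega_{x+1}$ for all $x>y$. This preserves the law, and the integral becomes $[u_y\to u_y']_y$.

Next, neither $Z_y$ nor $\tilde f(y+1)$ involves $\omega_y$ or $\omega_{y+1}$, and $\tilde f(y)$ is $u'_y$ with $\omega_{y+1}$ in place of $\omega_y$. So $[\tilde f(y)\to\tilde f(y+1)]_y+[\tilde f(y+1)\to u_y']_y$ has mean zero. It follows that
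$$\mathbf E\int_{\mathcal C_t}\alpha-\mathbf E\int_{\mathcal C_{t+1}}\alpha=\sum_y\mathbf E\oint_y+\sum_y\mathbf E\,\Pi_y,\tag{2.6}$$
where $\Pi_y$ is the integral of $\alpha$ along $Z_y(s,s)$ as $s$ runs around the pentagon $f(y),\tilde f(y),\tilde f(y+1),u_y',u_y$.

In case (a) the pentagon lies on a line, so $\Pi_y=0$. Write $A=\omega_{y-1}G(y-1)$ and $B=b(y)$. Path switching gives $f(y)^2(A_jB_k-A_kB_j)=Z_jZ_k\mu_{jk}(y,t)$. Also $Z_y(pf(y),qf(y))=Z\zeta$. The triangle is traversed clockwise, so Green's formula turns $\oint_y$ into the summand in (2.4). Finally, $\mathcal C_N$ is a point, and $\mathcal C_0$ moves the $k$th coordinate first. Summing (2.6) over $t$ proves (a).

In case (b) the same computation bounds $|\oint_y|$ by $C\sum_{j\ne k}\|\partial_j\Phi\|\mu_{jk}(y,t)$. The vertices of the pentagon are bounded combinations of $g(y)$, $g(y+1)$ and $f(y+2)$. By path switching, each $(j,k)$ minor of two of these vectors is bounded by the weight of the pairs of disjoint paths from the corresponding vertices. So the $j$th term of $\Pi_y$ is at most $C\|\partial_j\Phi\|$ times the probability that polymers $j$ and $k$ meet for the last time at $(y,t)$ or $(y+1,t)$. Both bounds sum to at most $Cm_j\|\partial_j\Phi\|$.

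The integrals over $\mathcal C_0$ and $\mathcal C_N$ equal $\Phi(H)(H_k^\pm-\theta-H_k)$, up to an error of at most $C\sum_j\|\partial_j\Phi\|P(X_t^j\ge X_t^k)$ with $t=0,N$. This proves (b). $\square$

**Remark 2.2.** Since $e^\theta\omega_vr(v)=\pi_v$, each $\zeta_j$ is the mean of a bounded function of the steps and the environment in row $t$. Likewise, $r$ at the first meeting point is read from the law of the next step. Suppose that two polymers first meet within a given block of rows with probability at least $1-\epsilon$, and that their laws in the block are within $\epsilon$ of $\nu_1,\nu_2$ in total variation. Then $\Gamma$ is within $C\epsilon$ of a bounded function of $\nu_1,\nu_2$ and the environment in the block. This function is (2.3) computed from $\nu_1,\nu_2$, with $r$ and $\zeta$ truncated to $[\kappa,1/\kappa]$.

**Lemma 2.3.** *Let $D_x=Y_N^\theta(x)-Y_N^\theta(0)$. Then $\mathbf Ee^{nD_x}\le e^{Cn^2|x|}$ for all $n,x,N$. For $x\ge1$, $|n|\le1$ and $N\ge N_0(x)$, we also have $\mathbf Ee^{nD_x}\ge e^{cn^2(x-1)}$.*

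*Proof.* By (2.2) the increments are bounded, so we may assume $|n|\le1$. Apply (2.4) to $\Phi=e^{n(h_2-h_1)}$. For $x\geq 1$ this gives
$$\mathbf Ee^{nD_{x+1}}-\mathbf Ee^{nD_x}\asymp n^2\,\mathbf E\Big[e^{nD_x}\sum_v\mu_{12}(v)(r(v)-1)^2\Big].$$
The upper bound follows.

For the lower bound, write $e^{-\theta}/r(v)=\omega_v+(1-\omega_v)s$, where $s\in[0,1]$ does not involve $\omega_v$. Since $\theta>0$ and $\omega_v$ is not constant, the average of $(r(v)-1)^2$ over $\omega_v$ is at least $c$. Changing $\omega_v$ changes $e^{nD_x}\mu_{12}(v)$ by a bounded factor. So the right side is at least $cn^2\mathbf E[e^{nD_x}M(0,x)]$.

It remains to show that $\mathbf EM(0,x)\to1$. Let the two polymers coalesce when they meet. By translation invariance, their gap has mean $x$ in every row. In a row where the gap is at most $R$, they meet with probability at least $\kappa^R$. Hence $1-\mathbf EM(0,x)\le x/R+\kappa^{-R}/N$. $\square$

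We call a process $W$ *sub-Gaussian* if $\mathbf Ee^{n(W(x)-W(y))}\le e^{Cn^2|x-y|}$. Chaining gives such a process the usual Gaussian tail bounds on oscillations and Hölder norms. In particular,
$$\mathbf P\Big(\sup_y\big(|W(y)-W(0)|-a|y|\big)>z\Big)\le Ce^{-caz}.\tag{2.7}$$

## 3 Bounds on the free energy

### 3.1 Exponential moments

**Proposition 3.1.** *For all $N$ and $0<n\le c$, we have $\log\mathbf Ee^{n|Y_N^\theta(0)|}\le C\big(1+nN\varpi_\theta(Cn)\big)$.*

*Proof.* Write $Y^\theta=Y_N^\theta(0)$. Let $\psi(n)=\log\mathbf Ee^{n(Y^\theta-\mathbf EY^\theta)}$ and $\Psi(\theta,n)=\max_\pm\psi(\pm n)$. Let $\mathbf E_n$ be the expectation tilted by $e^{nY^\theta}$. Apply (2.4) to $\Phi=e^{nh_1}h_2$, sum over the position of the second point, and use ergodicity. For $n$ of either sign,
$$n\psi'(n)\le C+Cn^2\,\mathbf E_n\sum_{y\ge1}M(0,y).$$

Two polymers are exchangeable after they meet. So, for $a>0$, Chernoff's bound gives
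$$M(0,y)\le2P(X_N^0\ge X_N^y)\le2e^{U+R-ay/2},\qquad U=Y^{\theta+a}+Y^{\theta-a}-2Y^\theta+N\varpi_\theta(a).\tag{3.1}$$
Here $U\ge0$, and $R\ge0$ has the tail (2.7). Thus $\sum_yM(0,y)\le C(1+U+R)/a$.

Take $a=B|n|$ with $B$ large. Let $\Psi^*$ be the maximum of $\Psi(\theta',n/2)$ over $\theta'\in\{\theta,\theta\pm a\}$. The entropy inequality states that $\frac{|n|}2\mathbf E_n\Xi\le n\psi'(n)+\log\mathbf Ee^{|n|\Xi/2}$. Apply it to $R$ and to each centered term of $U$, and absorb $n\psi'(n)$ on the left. Since $\psi\le n\psi'$, we get, with $d(\theta)=-\mathbf EY^\theta\ge0$,
$$\Psi(\theta,n)\le C+\frac CB\big(\Psi^*+|n|d(\theta)+|n|N\varpi_\theta(a)\big).\tag{3.2}$$

To bound $d$, let $v$ be a slope of $\lambda$ at $\theta$. Split $h^\theta_{N+N'}$ at row $N$, and apply (2.7) around $vN$ to the later part. This gives
$$\mathbf Eh^\theta_{N+N'}-\mathbf Eh^\theta_{N'}\le N\lambda(\theta)+N\varpi_\theta(a)+C/a+\mathbf E\max_\pm Y^{\theta\pm a}.$$
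The supremum of the left side over $N'$ is at least $N\lambda(\theta)$. Hence $|n|\min_\pm d(\theta\pm a)\le C(1+\Psi^*+|n|N\varpi_\theta(a))$. Convexity of $\mathbf Eh_N^\theta$ in $\theta$ gives $d(\theta)\le2d(\theta\pm a)+N\varpi_\theta(2a)$.

For large $B$, (3.2) therefore becomes
$$\Psi(\theta,n)\le C+\tfrac12\Psi^*+|n|N\varpi_\theta(2B|n|).$$
Iterate this inequality. Since $n$ is halved each time, the tilts stay within $2B|n|$ of $\theta$, and the remainder tends to zero. This bounds $\Psi$, and then $d$, as claimed. $\square$

### 3.2 Curvature

**Lemma 3.2.** *For each $\theta$ and all small $\delta$, $\varpi_\theta(\delta)\ge c\delta^3$.*

*Proof.* Let $N$ be large with $N\delta\varpi_\theta(\delta)\le1$, and write $Y=Y_N^\theta$. By (2.4) with $\Phi=h_1h_2$, then (3.1) with $a=\delta/2$, and Proposition 3.1,
$$\sum_x\operatorname{Cov}(Y(0),Y(x))\le C+C\sum_{y\ge1}y\,\mathbf EM(0,y)\le C\delta^{-4}.$$
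Apply Bessel's inequality to long spatial sums of $Y$. It shows that the left side is at least
$$\sum_t\Big(\sum_y\operatorname{Cov}(Y(0),\omega_{y,t})\Big)^2\ge\frac cN\Big(\mathbf E\sum_v\frac{\partial Y(0)}{\partial\omega_v}\Big)^2.$$
Here we used that
$$\frac{\partial Y(0)}{\partial\omega_v}=P(\text{the polymer visits }v)\,\frac{\pi_v-\omega_v}{\omega_v(1-\omega_v)}$$
is nonnegative and changes by a bounded factor with $\omega_v$.

The sum of these derivatives dominates the relative entropy of the polymer with respect to the walk, which is $\theta\partial_\theta h_N^\theta-h_N^\theta$. Its mean is at least $cN$, by convexity and $\lambda(\theta)/\theta>\lambda'(0+)$. So $N\le C\delta^{-4}$, and the lemma follows. $\square$

**Proposition 3.3.** *For small $\delta$, $\varpi_\theta(\delta)\le C\varpi_\theta(\delta/2)$, locally uniformly in $\theta$.*

*Proof. Step 1: curvature produces fluctuations.* Let $N=\lceil B/(\delta\varpi_\theta(\delta))\rceil$ and $x=\lfloor\epsilon\delta^{-2}\rfloor$. We claim that for small $\epsilon$ and large $B$,
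$$\mathbf E|Y_N^\theta(x)-Y_N^\theta(0)|\ge c\sqrt x.\tag{3.3}$$

Choose $\delta'\in[\delta,2\delta)$ maximizing $(2\delta-\delta')\varpi_\theta(\delta')$. Put $\beta=2\delta-\delta'$, $\Pi=N\varpi_\theta(\delta')$ and $\theta_\pm=\theta\pm\delta'$. By maximality, $\Pi\ge B/\beta$ and $N\varpi_\theta(\delta'+\beta/2)\le2\Pi$.

Choose $y$ so that $\ell(\theta')=N\lambda(\theta')-\theta'y$ has $\ell(\theta_+)=\ell(\theta_-)$. This common value is $\ell(\theta)+\Pi/2$. The function $\ell$ is $C\Pi/\beta$-Lipschitz within $\delta'+\beta/4$ of $\theta$. Let $a=\beta/\sqrt B$. By Proposition 3.1, if $\theta_0\in\{\theta,\theta_\pm\}$ and $|\theta'-\theta_0|\le a$, then
$$\mathbf E\big|\log E_0^\omega e^{\theta'(X_N-y)}-\ell(\theta_0)\big|\le C\Pi/\sqrt B.$$

Chernoff's bound now shows that the $\theta_-$-polymer from $x$ ends to the right of $y$ with probability at most $e^{-\Pi/4}$. This holds outside a set of environments whose probability vanishes as $B\to\infty$.

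The same bound holds for the probability that a $\theta_+$-polymer from $0$, of arbitrarily large length, has $X_N<y$. Indeed, let $R$ be the variable in (2.7) for its free energy on row $N$, centered at $y$, and write $X=X_N-y$. By Cauchy–Schwarz, that probability is at most
$$e^{2R}\,E^\omega e^{\theta X+a|X|}\,E^\omega e^{\theta_+X+a|X|}\big/\big(E^\omega e^{\theta_+X}\big)^2.$$

Let $D^\pm$ be the centered increments over $[0,x]$ for these two polymers. By (2.1), $D^-\le D^++4\delta x+\log4$ with probability near one. Both variables have mean zero and are sub-Gaussian, so $\mathbf E|D^+-D^-|$ is a small multiple of $\sqrt x$. Lemma 2.3 gives $\mathbf E|D^+|\ge c\sqrt x$. Uncentered increments are monotone in the tilt, so passing from $\theta_-$ to $\theta$ costs at most $4\delta x$ in $L^1$. This proves (3.3).

*Step 2: fluctuations accumulate.* Suppose that $N'=mkN$ satisfies $N'\delta\varpi_\theta(\delta/2)\le1$. We show that $m$ is bounded when $k$ is a large constant. By Proposition 3.1, $\delta Y_s^{\theta'}$ has uniform exponential tails for $s\le N'$ and $|\theta'-\theta|\le\delta/4$.

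Since $\mathbf EY_N^\theta\le0$, (3.3) and Lemma 2.3 show that, with probability at least $c$, we have $\delta Y_N^\theta\le-c$ on an interval of length $c\delta^{-2}$. Let $v$ be a slope of $\lambda$ at $\theta$. Take $k$ consecutive blocks of $N$ rows. Let $\mathcal B$ be the event that $\delta Y_N^\theta\le-c$ in each block, for all starting points within $k\delta^{-2}$ of the line $x=vt$. This event is decreasing, and $\mathbf P(\mathcal B)\ge c(k)$ by Harris's inequality.

Split the paths according to whether they lie in this window at all $k+1$ block boundaries.

- On $\mathcal B$, those that do contribute at most $-ck+\xi$ to $\delta Y^\theta_{N'}$. Here $\xi/\delta$ is the free energy before the blocks plus the maximum over the window of the free energy after them. We have $\mathbf E\xi_+\le C\sqrt k$.
- By (2.7) and Chernoff's bound with tilts $\theta\pm\delta/4$, the others contribute at most $-ck+\xi'$, with $\mathbf E\xi'_+\le C\log k$.

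Both $\xi$ and $\xi'$ are increasing in $\omega$. So for large $k$, Harris's inequality gives $\mathbf E[\delta Y^\theta_{N'}\mid\mathcal B]\le\mathbf E\delta Y^\theta_{N'}-1$. There are $m$ independent events of this form. Bessel's inequality gives $mc(k)\le\operatorname{Var}(\delta Y^\theta_{N'})\le C$. $\square$

Thus $\lambda''$ is locally a nonzero doubling measure. In particular, $\lambda$ is $C^1$ and strictly convex.

### 3.3 Limit landscapes

Fix $\theta$, and put $v=\lambda'(\theta)$ and $\tau=1/(\delta\varpi_\theta(\delta))$. Associate with $(x,s)$ the lattice point $(\bar x,\bar s)=(\lfloor\delta^{-2}x+v\tau s\rfloor,\lfloor\tau s\rfloor)$. Define
$$\mathcal L^\delta(x,s;y,t)=\delta\big[\log T_{\bar s,\bar t}(\bar x,\bar y)+\theta(\bar y-\bar x)-\lambda(\theta)(\bar t-\bar s)\big],$$
$$\Lambda^\delta(a)=\delta\tau\big[\lambda(\theta+a\delta)-\lambda(\theta)-a\delta v\big].$$
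By doubling, $\Lambda^\delta(\pm1)\asymp1$, and for $0<a\le a'\le c/\delta$,
$$c(a'/a)^{1+c}\le\Lambda^\delta(\pm a')/\Lambda^\delta(\pm a)\le C(a'/a)^C.\tag{3.4}$$

A *limit landscape* is a subsequential limit $(\mathcal L,\Lambda)$ as $\delta\to0$. To work *at scale $\sigma$* is to replace $\delta$ by $\delta/\sigma$. Height, space and time are then measured in the units
$$\sigma,\qquad\sigma^2,\qquad t(\sigma)=\sigma/(\Lambda(1/\sigma)+\Lambda(-1/\sigma)).$$
This gives another limit landscape, so all uniform estimates hold at every scale. By (3.4), $t(\sigma)/\sigma$ tends to $0$ as $\sigma\to0$ and to $\infty$ as $\sigma\to\infty$. A *slab* is the part of the environment or landscape in a time interval.

**Proposition 3.4.** *The fields $\mathcal L^\delta$ are tight for locally uniform convergence on $\{s<t\}$. Every limit landscape has the following properties, with uniform constants and for all $z\ge C$.*

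**(L1)** *$\mathcal L$ is continuous, and $\mathcal L(x,r;y,t)=\max_w[\mathcal L(x,r;w,s)+\mathcal L(w,s;y,t)]$. For $x<x'$, the difference $\mathcal L(x',s;y,t)-\mathcal L(x,s;y,t)$ is nondecreasing in $y$. Disjoint slabs are independent. The law is invariant under translations and under $(x,s;y,t)\mapsto(-y,-t;-x,-s)$.*

**(L2)** *Each value of $\mathcal L$ has all exponential moments. The process $Y_t^a(x)=\max_y[\mathcal L(x,0;y,t)+a(y-x)]$ is sub-Gaussian, has mean at most $t\Lambda(a)$, and satisfies, for $n>0$,*
$$\log\mathbf Ee^{n|Y_t^a-t\Lambda(a)|}\le C+Cnt\,[\Lambda(a+Cn)+\Lambda(a-Cn)-2\Lambda(a)].$$

**(L3)** *Outside an event of probability $e^{-z^c}$, for all $x,y$ and $0\le s<t\le3$,*
$$\mathcal L(x,s;y,t)\le z+|x|^{1/4}-c|y-x|^{1+c},\qquad\mathcal L(x,s;x,t)\ge-z-|x|^{1/4}.$$

**(L4)** *Let $t\in[1/3,3]$ and $a=z^C$. Outside an event of probability $e^{-z^c}$, for all $|y|\le z$, the increments of $\mathcal L(\cdot,0;y,t)$ on $[-z,z]$ lie between those of $Y_t^{-a}(x)-ax$ and $Y_t^a(x)+ax$.*

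**(L5)** *Let $J_i\subset[-L,L]$ be intervals at mutual distance at least $z$. The restrictions of $\mathcal L\vee(-z^c)$ to $\{x,y\in J_i,\ 0\le s<t\le3\}$ are within total variation distance $CLe^{-z^c}$ of being independent.*

*Replacing $T$ by $P$ changes $\mathcal L^\delta$ by $o(1)$ in probability, locally uniformly.*

*Proof.* We prove the estimates on the lattice, up to errors $O(\delta\log(1/\delta))$. There the slope $|y-x|^c$ in (L3) is capped at $\delta^{-c}$.

Let $t$ be of order one, $C\le a\le c/\delta$, and $\ell=\Lambda^\delta(a)/a$. Use Proposition 3.1 with $n=ca\delta$ and $c$ small. By doubling, for any fixed number of tilts $|a'|\le Ca$, we have $|Y_t^{a'}-t\Lambda^\delta(a')|\le\Lambda^\delta(a)$ outside an event of probability $Ce^{-ca\Lambda^\delta(a)}$. By Chernoff's bound and (3.4), the polymer of tilt $0$ then moves by at most $C\ell$, and those of tilts $\pm C'a$ move beyond $\pm3C\ell$, each with probability near one.

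Since $Pe^{\theta'\cdot}=(1-e^{-\theta'})Te^{\theta'\cdot}$, (2.1) for $T$ gives (L4). Using this comparison in both variables, together with Lemma 2.3, we get $|\mathcal L^\delta(x,0;y,t)|\le C\Lambda^\delta(a)$ for $|x|,|y|\le\ell$, with the same bound on the exceptional probability. As $a\ge c\Lambda^\delta(a)^c$, these tails are superexponential. The comparison also gives Hölder bounds in $x$ and $y$.

The same bounds hold for short slabs at their own scale, down to a bounded number of rows, where ellipticity suffices. Combine them with
$$\max_wT_{r,s}(x,w)T_{s,t}(w,y)\le T_{r,t}(x,y)\le\sum_{w=x}^yT_{r,s}(x,w)T_{s,t}(w,y).$$
It follows that moving any argument of $\mathcal L^\delta$ by $\epsilon$ changes it by $O(p^C\epsilon^c)$ in $L^p$, down to the lattice spacing. Kolmogorov's criterion gives tightness, and stretched exponential tails for suprema on compact sets. Properties (L1) and (L2) pass to the limit.

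For (L3) with $t-s\ge1$, extend the path to run from $(\lfloor x\rfloor,-1)$ to $(\lfloor y\rfloor,4)$, and use $\mathcal L\le Y^a-a(y-x)$ with $a=\pm|y-x|^c$. A union bound over boxes and dyadic time scales gives the general case.

For (L5), resample the environment outside the $z/3$-neighborhood of $J_i$, independently for each $i$. The resulting landscapes are independent. By (L3), paths that leave this neighborhood do not affect the truncated values.

Finally, $P(x,y+1)\ge\kappa^2P(x,y)$. For $m=\lceil\epsilon/\delta\rceil$, equicontinuity gives $T(x,y-m)\ge2T(x,y)$. So $\kappa^{2m}T(x,y)/m\le P(x,y)\le T(x,y)$, and $\epsilon$ is arbitrary. $\square$

By (L1) and (L3), maximizing paths, or *geodesics*, exist and are continuous.

## 4 The stationary solution

For $a\in\{0,-1\}$, take terminal data $e^{(\theta+a\delta)x}$ on a row $N$ chosen uniformly from $[N_\delta,2N_\delta]$. Here $N_\delta\gg\tau/\delta$ is so large that the lower bound of Lemma 2.3 applies for $x\le\delta^{-3}$. Center and rescale $\log f$ as in $\mathcal L^\delta$, and subtract its value at the origin. Along a further subsequence it converges, jointly with $\mathcal L^\delta$, to a field $\mathcal U^a$ with
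$$\mathcal U^a(x,s)=\max_y[\mathcal L(x,s;y,t)+\mathcal U^a(y,t)].$$
The increments of $\mathcal U^a(\cdot,t)$ are independent of the landscape before time $t$, and their law does not depend on $t$. The process $\mathcal U^a(x,0)-ax$ is sub-Gaussian, and $\mathbf Ee^{n(\mathcal U^a(x,0)-ax)}\ge e^{cn^2|x|}$. This section proves the following.

**Proposition 4.1.** *In every limit landscape, $\mathcal U^0(\cdot,0)$ is a two-sided Brownian motion with some variance $K\in[c,C]$.*

### 4.1 Ridges, gates and ties

**Lemma 4.2.** *Every limit landscape has a time $t\in[c,C]$ with $\mathbf P(\mathcal L(0,0;0,t)>c)>c$.*

*Proof.* The set of limit laws is compact. So it suffices to rule out that $\mathcal L(0,0;0,t)\le0$ almost surely for all $t$. In that case $\mathcal L\le0$ everywhere. Otherwise $m$ consecutive gains, followed by a return to the axis at scale $\sqrt m$, which costs $O(\sqrt m)$, would give a positive value.

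We first note that for every $n>0$,
$$\limsup_{t\to\infty}t^{-1}\log\mathbf Ee^{-n\mathcal L(0,0;0,t)}\le0.\tag{4.1}$$
Bound $\mathcal L(0,0;0,t)$ below by the average over $m$ routes that follow distant vertical lines, in blocks of duration $s$. By (L5), the left side is at most $(m/s)\log\mathbf Ee^{-(n/m)\mathcal L(0,0;0,s)}$. As $m\to\infty$ this tends to $-n\mathbf E\mathcal L(0,0;0,s)/s$, which vanishes as $s\to\infty$.

Let $\mathcal U=\mathcal U^{-1}$. Choose $n>0$ so that $\mathbf Ee^{n\mathcal U(x,0)}\ge e^{nx}$ for $x>0$. Let $t=Bx$, and let $y$ be a maximizer for $\mathcal U(x,0)$ at time $t$. If $y\le0$, then (L1) gives
$$\mathcal U(x,0)\le\mathcal L(x,0;0,t)-\mathcal L(0,0;0,t)\le-\mathcal L(0,0;0,t).$$

Let $R=\sup_w(|\mathcal U(w,t)-\mathcal U(0,t)+w|-|w|/2)$. If $y>0$, then $\mathcal U(x,0)\le\mathcal U(0,t)+R$. On the other hand, if $Y=\max_w[\mathcal L(x,0;w,t)-w/2]$ is positive, it is attained at some $w<0$, and $\mathcal U(x,0)\ge\mathcal U(0,t)+Y-R$. So $y>0$ forces $Y\le2R$. For large $B$ this has probability at most $Ce^{-ct}$, by (L2) and $\Lambda(-1/2)>0$. By Cauchy–Schwarz,
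$$e^{nx}\le\mathbf Ee^{-n\mathcal L(0,0;0,Bx)}+Ce^{Cn^2x-cBx}.$$
For large $B$ this contradicts (4.1). $\square$

Since $\mathbf E\mathcal L\le0$, the variable in Lemma 4.2 has variance at least $c$.

For a slab, write $\mathcal L(x,y)$ for the kernel from its first time to its last. We call a slab *ordinary* if it has its original law. The next lemma builds a *ridge* of height $h$ and precision $\eta$ at the origin.

**Lemma 4.3.** *Let $h\ge0$ and $\eta>0$. For small $\delta$ there are a slab of duration at most $\eta$, and a coupling on it of an ordinary environment $\omega$ with an environment $\hat\omega\ge\omega$ whose law is at most $C(h,\eta)\mathbf P$, such that with probability at least $1-\eta$,*
$$\hat{\mathcal L}(x,y)\le\max\big\{\mathcal L(x,y),\ h-(|x|+|y|)/\eta\big\}+\eta\quad\text{for all }x,y,\qquad\max_{|x|,|y|\le\eta}\hat{\mathcal L}(x,y)\ge h-\eta.$$
*The same holds in every limit landscape.*

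*Proof.* Take $\sigma$ small. Divide time into steps whose duration is given by Lemma 4.2 at scale $\sigma$. Call $\{|x|\le\sigma\}$ the corridor.

Consider the conditional median of $\mathcal L(0,0)$ over one step, given the environment in the corridor. It is an increasing function. By the proof of (L5), it approximates $\mathcal L(0,0)$ outside an event of probability $e^{-\sigma^{-c}}$. So there is an increasing corridor event, of probability at least $c$, on which the step gains $c\sigma$ outside that exceptional event. By Harris's inequality, conditioning on it can be realized by raising $\omega$ in the corridor.

Condition successive steps in this way. Stop after the first step at which some value of $\hat{\mathcal L}$ between two corridor points reaches $h$, and use at most $1+Ch/\sigma$ steps. The total duration tends to zero with $\sigma$. With probability tending to one, the level $h$ is reached, each step satisfies (L3) at scale $\sigma$ with $z=\sigma^{-1/2}$, and the ordinary slab satisfies the corresponding bound at its own scale.

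Extending the successful path vertically gives the lower bound. For the upper bound, note that paths avoiding the corridor keep their weight. Cut any other path at its first visit to the corridor, at its last visit before the final conditioned step, and at the two ends of that step. One piece contributes at most $h$. Each of the others is ordinary or lies in a single step, so it is controlled by (L3) at a small scale. $\square$

For intervals $I,J$ and a lattice slab, define the unscaled quantity
$$q(I,J)=\max\log\frac{P(x,y)P(x',y')}{P(x,y')P(x',y)},$$
where the maximum is over lattice points $x\le x'$ in $I$ and $y\le y'$ in $J$. By path switching, two bridges from $I$ to $J$ meet with probability at least $e^{-q}$, with equality for the maximizing endpoints. If $q\le\epsilon$, then $P$ has rank one on $I\times J$ up to a factor $e^{\pm\epsilon}$. We then call the slab a *gate*.

**Lemma 4.4.** *For every $\epsilon>0$, compact $J$, and slab of positive duration, there is $\rho>0$ such that $\mathbf P(q([-\rho,\rho],J)>\epsilon)\le\epsilon$ for all small $\delta$.*

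*Proof.* Take $t$ from Lemma 4.2. Let $H^r$ be the rescaled free energy from $(r,0)$, with terminal data $\min(1,\kappa^{\bar y-\cdot})$ placed at $(r,t)$. It equals $\mathcal L^\delta(r,0;r,t)+o(1)$. The covariance of $H^0$ and $H^r$ is at least $c$ for small $r$, and is small for large $r$ by (L5). By (2.5), its derivative in $r$ is bounded by $C$ times the averaged probability that the two polymers meet. So this probability is at least $c$ for some $r\in[c,C]$. Since $q$ is monotone in the intervals,
$$\mathbf P(q(I,I)\le C)\ge c,\qquad I=[-c,c].\tag{4.2}$$

Now choose $m$ small, well separated scales. At the $k$th scale, consider a slab starting at time $1$ and made of three parts: a ridge of height $h$, a slab satisfying the event in (4.2), and another such ridge. These $m$ slabs are disjoint.

In the units of the $k$th scale, let $b$ be the profile arriving at this slab from a point of $[-1,1]$ at time zero. Let $f$ be the profile from the end of the slab to a point of $J$ at the final time, normalized by $f(0)=0$. Let $\mathcal R_k$ be the event that all such profiles satisfy
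$$b(w)\le z-3|w|,\qquad f(w)\le z+|w|,\qquad b,f\ge-z\ \text{ on }[-1,1].$$
By (L3) and (L4), $\mathbf P(\mathcal R_k)\ge1-\epsilon/10$ for large $z$. This event is independent of the $k$th slab.

Take $h$ large and the precision small. For all such $b,f$, a path that misses $I$ at either end of the middle part then loses at least $1$ against a path using both ridges. By Lemma 4.3, the event $\mathcal V_k$ that the $k$th slab has this property, and has $q(I,I)\le C$ in its middle part, has probability at least $c(\epsilon)$.

The $\mathcal V_k$ are independent. By the law of large numbers and Markov's inequality, for large $m$ at least $c(\epsilon)m/4$ of the events $\mathcal V_k\cap\mathcal R_k$ occur, with probability at least $1-\epsilon$. Let $\rho$ be the spatial unit of the smallest scale. Two bridges from $[-\rho,\rho]$ to $J$ then pass through all these intervals $I$ with probability $1-o(1)$. They meet in each middle part with conditional probability at least $e^{-C}$. Taking $m$ large finishes the proof. $\square$

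An *observable* of a slab is a finite variable $H=\sup_{x,y}[\beta(x)+\mathcal L(x,y)+\alpha(y)]$, with deterministic profiles $\beta,\alpha$ taking values in $[-\infty,\infty)$. Let $H^{(r)}$ be obtained by translating both profiles by $r$. Approximate by finitely supported profiles and sum (2.5). For $H_*$ with compactly supported profiles, and smooth $\Phi$ with $\Phi$ and its derivatives bounded, we get
$$\big|\mathbf E[\Phi(H_1,\dots,H_k)(H_*-H_*^{(r)})]\big|\le Cr\sum_j\mathbf E|\partial_j\Phi|.\tag{4.3}$$
This lets us tune a near tie to arbitrary precision.

**Lemma 4.5.** *There is $c_0>0$ such that for every small $\sigma$, some slab of duration at most $Ct(\sigma)$ has the following property. Let $H_1,\dots,H_9$ be observables. Suppose that the profiles of $H_i$, $i=1,2$, are supported within $c_0\sigma^2$ of $y_i$, where $|y_1-y_2|\ge1$. Suppose that the two numbers $\sup\beta_i+\sup\alpha_i$ differ by at most $c_0\sigma$. Let $\mathfrak m=\min(H_1,H_2)-\max_{j\ge3}H_j$, and assume $\mathbf P(\mathfrak m\ge2)\ge1-c_0$. Then for every Borel set $A\subset[-c_0\sigma,c_0\sigma]$,*
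$$\mathbf P(H_2-H_1\in A,\ \mathfrak m\ge1)\ge|A|.$$

*Proof.* Use the slab of Lemma 4.2 at scale $\sigma$. It suffices to treat an interval $A$. Let $D=H_2-H_1$. Let $\phi$ increase from $0$ to $1$ across $A$, with $\phi'\le2/|A|$. Let $\chi$ be a smooth function of the $H_j$, with bounded gradient, between $\mathbf 1_{\mathfrak m\ge2}$ and $\mathbf 1_{\mathfrak m\ge1}$.

For small $c_0$, $D/\sigma$ is close in $L^2$ to a difference of two nearly independent copies of the variable in Lemma 4.2. Hence $\mathbf E[\phi(D)D]\ge c\sigma$. Take $r=R\sigma^2$, with $R$ a large constant. By (L5), $D^{(r)}$ is nearly independent of $D$, and it is nearly centered. So (4.3) gives
$$c\sigma/2\le\mathbf E[\chi\phi(D)(D-D^{(r)})]\le CR\sigma^2\big(\mathbf E[\chi\phi'(D)]+1\big).$$
Thus $\mathbf E[\chi\phi'(D)]\ge2$ for small $\sigma$. $\square$

### 4.2 Surgery at the meeting point

Fix $x_1<x_2$ and write $\mathcal U=\mathcal U^0$. Let $\Gamma$ be a joint subsequential limit of $\Gamma(\bar x_1,\bar x_2)$. Put
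$$b_i(y,s)=\mathcal L(x_i,0;y,s),\qquad w=b_2-b_1,\qquad b^a=\max(b_1+a,b_2).$$
The function $w(\cdot,s)$ is continuous and nondecreasing. Let $y_a(s)$ be the point where it equals the *level* $a$. When this point exists, it is unique for all but countably many $a$. The *meeting time* $\mathcal T$ is the first $s$ at which $b_1+\mathcal U$ and $b_2+\mathcal U$ have a common maximizer. Lemma 4.4, used at a large scale, shows that $0<\mathcal T<\infty$ almost surely.

The *data* around a slab $[s,s']$ are $b_1(\cdot,s)$, $b_2(\cdot,s)$ and the increments of $\mathcal U(\cdot,s')$. They are independent of the slab, and their law does not depend on $s'\ge s$.

Fix a scale and work in its units. Let $b$ and $f$ be $b^a(\cdot,s)$ and $\mathcal U(\cdot,s')$, centered at $y_a(s)$ and normalized to vanish there. For a large constant $C_1$, call the level $a$ *$z$-regular* if $y_a(s)$ exists and

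1. $b$ and $f$ have $\frac13$-Hölder seminorm at most $z$ on $[-2,2]$, and are at most $z|y|$ for $|y|\ge1$;
2. $b+f\le z^{C_1}$ everywhere.

Call it *$z$-good* if, in addition, a fresh slab of duration $3$ has $\max(b+\mathcal L+f)\le z^{C_1}$ with probability at least $e^{-z}$.

**Lemma 4.6.** *For large $z$ and small $\epsilon$ there is $c_1>0$ with the following property. At each scale there are numbers $t\in(0,1)$ and $K_*\in[0,C]$, not depending on $x_1,x_2$, as follows. Consider a slab $(s,s+t]$ and a cell $[k,k+1)$, $k\in\mathbf Z$. Let $\mathsf A$ be the set of $z$-good levels with $y_a(s)$ in the cell. There is a function $G\in[0,1]$ of the data and of the landscape in the slab such that:*

*(i) $\mathbf E[G\mid\text{outside}]\ge c_1|\mathsf A|$.*

*(ii) On $\{G>0\}$, $\mathcal T$ lies in the slab, and all maximizers of $(b_1+\mathcal U)(\cdot,s)$ lie within $1/4$ of $k-1/2$.*

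*(iii) $|\mathbf E[(\Gamma-K_*)G\mid\text{outside}]|\le C\epsilon\,\mathbf E[G\mid\text{outside}]$.*

*Here "outside" means the landscape outside the slab and the increments of $\mathcal U$ after it.*

*Proof. Step 1: distant competitors.* Let $b,f$ belong to a good level. Let $p$ be the probability that an ordinary slab of duration $t'$ has $\max(b+\mathcal L+f)>M$. A slab of duration $3$ contains $n=\lfloor3/t'\rfloor$ independent such slabs. A path through any one of them can be extended vertically. So by goodness and (L3),
$$e^{-z}\le(1-p)^n+2n\exp\big(-((M-z^{C_1})/2)^c\big).$$
We can therefore choose $t_*$ small, and then $M$, so that $p\le\epsilon^3$ for all $t'\in[t_*/2,t_*]$.

*Step 2: a law $\mathbf Q$ for the slab.* Put $y_1=k-1/2$ and $y_2=k+3/2$. Build the slab from the pieces
$$R_1,\ S_1,\ R_2,\ S_2,\ S_3,\ R_3,\ S_4,\ R_4,\ S_5,$$
in this order, and let $t$ be their total duration.

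- The $S_i$ are ordinary. The slab $S_1$ comes from Lemma 4.5 with a small $\sigma$. The slab $S_2$ is much thinner. Each of $S_3,S_4,S_5$ has duration $t_*/5$.
- Each of $R_1,R_2$ is a ridge at $y_1$ followed by a ridge at $y_2$. Each of $R_3,R_4$ is a single ridge at $y_1$.
- All ridges have height $h$, except that those in $R_1$ have heights $h+h_1$ and $h+h_2$.

By condition 2, $\mathsf A$ has diameter at most $2z^{C_1}$. Choose $\mathsf A'\subset\mathsf A$ of diameter at most $c_0\sigma$ with $|\mathsf A'|\ge c(z,\sigma)|\mathsf A|$. Fix $a_0\in\mathsf A'$ and use the profiles $b,f$ of this level. Choose $h_1,h_2\ge0$ from a fixed finite set, as functions of $S_3$, so that the two numbers $b(y_i)+h_i+\mathcal L_{S_3}(y_i,y_1)$ differ by at most $c_0\sigma/2$ outside an event of probability $\epsilon^3$.

Say that a path follows *route $i$* if it is

- within $\rho$ of $y_i$ at both ends of $R_1$ and $R_2$,
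- within $1/4$ of $y_i$ at the end of $S_2$,
- within $\rho$ of $y_1$ at both ends of $R_3$ and $R_4$,
- in a large compact interval $J$ at the final time.

Choose, in this order, $J$, $\sigma$, $h$, the duration of $S_2$, $\rho\le c_0\sigma^2$, and the precision of the ridges. Outside an event of probability $C\epsilon^3$, the best path on each route then beats every path on neither route by at least $2$. Indeed, by the coupling of Lemma 4.3 and Step 1, a path that uses no ridge has value at most $M+1$. By (L3) and condition 1, a path that profits from some but not all of $R_1,\dots,R_4$ has value at most $3h+C(z,\epsilon)$. Each route has value at least $4h-C(z,\epsilon)$. Changing sides, moving by $1/4$ in $S_2$, or ending outside $J$ costs as much as we wish.

By Lemma 4.4 we may also take $\rho$ so small that, with probability at least $1-\epsilon$, four gates have $q\le\epsilon$. These are $S_2$ along each route, $S_4$, and $S_5$, on the intervals that define the routes.

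The resulting law satisfies $\mathbf Q\le C'\mathbf P$, with $C'$ depending only on $z$ and $\epsilon$. Call $(R_2,\dots,S_5)$ the *core*. Its $\mathbf Q$-law does not depend on the data.

*Step 3: the weight.* Condition on all pieces except $S_1$. Classify the part of a path before $S_1$, and the part after it, as route 1, route 2, or other. This gives nine observables of $S_1$, with $H_i$ the value of route $i$.

Let $\mathcal O$ be the event that these satisfy the hypotheses of Lemma 4.5, and that $\mathcal L_{S_4}(x,y)$ is a function of $x$ plus a function of $y$ within $\rho$ of $y_1$. By Step 2 and Markov's inequality, $\mathbf Q(\mathcal O)\ge1-C\epsilon$. Let
$$\mathcal Y=\{a_0+H_2-H_1\in\mathsf A',\ \mathfrak m\ge1\},\qquad G=\frac1{C'}\frac{d\mathbf Q}{d\mathbf P}\,\frac{|\mathsf A'|\,\mathbf 1_{\mathcal O\cap\mathcal Y}}{\mathbf Q(\mathcal Y\mid\text{all pieces except }S_1)}.$$
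Lemma 4.5 gives $G\le1$. Also $\mathbf E[G\mid\text{outside}]=|\mathsf A'|\mathbf Q(\mathcal O)/C'$, which is (i).

On $\mathcal Y$, the level $a=a_0+H_2-H_1$ has $y_a(s)$ in the cell. So $w(\cdot,s)<a$ near $y_1$, and $w(\cdot,s)>a$ near $y_2$. It follows that route $i$ is strictly optimal for paths from $x_i$. The product form of $S_4$ gives a common maximizer at its end. This proves (ii).

*Step 4: the value of $\Gamma$.* On $\{G>0\}$, lattice polymer $i$ follows route $i$ with probability $1-o(1)$. The polymers are exchangeable after they meet, so they meet before the end of $S_2$ with probability $o(1)$.

Suppose that the four gates hold. Then the polymers meet by the end of $S_4$ with probability at least $1-C\epsilon$. Moreover, the gates in $S_2$ and $S_5$ make their laws between these two slabs $C\epsilon$-close to laws determined by the environment in the core. By Remark 2.2, $\Gamma$ is within $C\epsilon$ of a bounded function $\Gamma_*$ of that environment.

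Include the countably many variables $\Gamma_*$ and gate indicators in the subsequential limit. Together with the landscape in the core, they are independent of the other pieces and of the outside. Put $K_*=\mathbf E_{\mathbf Q}\Gamma_*$, which does not depend on $s$, $k$ or the data. Under the measure weighted by $G$, the core has the law $\mathbf Q(\cdot\mid\mathcal O)$. This gives (iii). $\square$

We next show that there are enough good levels. Fix a small dyadic $t_0$, let $t_j=2^{-j}t_0$, and define $\sigma_j$ by $t(\sigma_j)=t_j$. Let $I$ range over the dyadic intervals of length $t_j$ in $[2t_0,1/t_0]$. The data of $I$ are those around the concentric slab $[s,s+3t_j]$, at scale $\sigma_j$. Define
$$H^a=\max_y(b^a+\mathcal U)(y,r),\qquad d^a(r)=H^a-\max_{y:\,w(y,r)=a}(b^a+\mathcal U)(y,r).$$
The number $H^a$ does not depend on $r$. With $a_*=\mathcal U(x_2,0)-\mathcal U(x_1,0)$, we have $d^a\ge|a-a_*|$. On triples consisting of $I$, $a$ and the randomness, define
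$$\nu_j=\sigma_j^{-1}\sum_I\int da\,\mathbf P,\qquad E_j=\Big\{\inf_{r\in I}d^a(r)\le\sigma_j\Big\}.$$

**Lemma 4.7.** $\sup_j\nu_j(E_j,\ \text{not }z\text{-good})\to0$ *as* $z\to\infty$.

*Proof.* Constants may depend on $x_1,x_2,t_0$. Let $N_j=1+\max_{i\le j}\nu_i(E_i)$, which is finite.

*Step 1: counting regular levels.* We may replace $\mathcal U(\cdot,s+3t_j)$ by $\mathcal U(\cdot,s)$ without changing the law of the data. Condition 2 then says that $d^a(s)\le z^{C_1}\sigma_j$. This implies $E_i$ for an interval $O(\log z)$ generations coarser. If there is no such interval, use $d^a\ge|a-a_*|$ instead. Thus
$$\nu_j(z\text{-regular})\le z^CN_j.\tag{4.4}$$

*Step 2: consequences of $E_j$.* Work in the centered units of the data. Suppose that condition 1 holds, that the slab satisfies (L3), and that $E_j$ occurs, witnessed by $(y,r)$. The geodesics from $x_1$ and $x_2$ to $(y,r)$ are both optimal for $b^a$. So at each earlier time they lie on opposite sides of $y_a$.

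One of them is therefore at distance at least $|y|$ from $y$ at time $s$. By (L3), $b^a(y,r)\le z^C-5z|y|$, while $\mathcal U(y,r)\le z^C+3z|y|$. Since $H^a\ge-z$, we get $|y|\le z^C$ and $H^a\le z^C$. By (L3) again, both geodesics, and hence $y_a$, stay within $z^C$ during $[s,r]$.

Outside an event of conditional probability $e^{-z^c}$, the vertical path at a maximizer of $b+f$ loses at most $z$. Then condition 2 holds as well, provided $C_1$ was chosen large. We also see that a regular level that is not good satisfies $E_j$ with conditional probability at most $Ce^{-z^c}$.

*Step 3: regularity improves at smaller scales.* Let $k=\lceil C_2\log z\rceil\le j$. Suppose that $E_j$ occurs and that the ancestor of $I$ in generation $j-k$ is $z^2$-regular. This ancestor satisfies $E_{j-k}$. In its units, the following hold outside an event of conditional probability $e^{-z^c}$.

- The center $y_a(s)$ for $I$ lies in $[-z^C,z^C]$, by Step 2.
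- On a window twice as large, both profiles of $I$ have increments between those of two sub-Gaussian processes with slopes $\pm z^C$, by (L3) and (L4).
- Beyond this window, both profiles are at most $z^C|y|$.

For large $C_2$, a slope $z^C$ becomes less than one at scale $\sigma_j$. The sub-Gaussian parts satisfy condition 1 with constant $z/4$ at every center in the window, outside an event of probability $z^Ce^{-cz^2}$. With Step 2, it follows that $I$ is $z$-regular. Using (4.4),
$$\nu_j(E_j,\text{ not }z\text{-regular})\le z^C\nu_{j-k}(E_{j-k},\text{ not }z^2\text{-regular})+Ce^{-z^c}N_j.$$

If $j<k$, apply (L3) and (L4) at unit scale, with a small power of $z$. The same argument bounds the left side by $Ce^{-z^c}$, since there are at most $z^C$ intervals and $|a-a_*|\le\sigma_j$ on $E_j$.

Iterate along $z,z^2,z^4,\dots$, and add the regular levels that are not good. This gives
$$\nu_j(E_j,\text{ not }z\text{-good})\le Ce^{-z^c}N_j.\tag{4.5}$$

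*Step 4: closing the bound.* Apply Lemma 4.6 at scale $\sigma_j$, to every starting time $s$ above and every cell. By (ii), the weights sum to at most one. So (i) gives $\nu_j(z\text{-good})\le1/c_1$, uniformly in $j$. For one large $z$, (4.5) now yields $\nu_j(E_j)\le1/c_1+N_j/2$. Hence $N_j$ is bounded, and (4.5) proves the lemma. $\square$

*Proof of Proposition 4.1.* We first show that $m=\mathbf E[\Gamma\mid\mathcal L,\mathcal U]$ is constant.

Suppose that $2t_0<\mathcal T<1/t_0$. Follow a geodesic $\gamma$ from $x_1$ to a common maximizer at time $\mathcal T$. The continuous function $a(r)=w(\gamma(r),r)$ is less than $a_*$ at time $2t_0$ and equals $a_*$ at time $\mathcal T$. Also $d^{a(r)}(r)=a_*-a(r)$. So for large $j$, every level in $[a_*-\sigma_j,a_*]$ satisfies $E_j$ for some $I$. That is,
$$\sigma_j^{-1}\sum_I\int\mathbf 1_{E_j}\,da\ge1.\tag{4.6}$$

Given $\epsilon$, choose $t_0$ so that $\mathbf P(2t_0<\mathcal T<1/t_0)\ge1-\epsilon$. Choose $z$ so that the supremum in Lemma 4.7 is at most $\epsilon$. Let $G_j\le1$ be the sum of the weights used in Step 4 above.

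Let $\Psi\in[0,1]$ be a continuous function of $(\mathcal L,\mathcal U)$. Let $\Psi_s$ be its value after a slab starting at $s$ is deleted and the two sides are composed. Then $\Psi_s$ is a function of the outside, and its joint law with the data does not depend on the duration of the deleted slab. As this duration tends to zero, $\sup_s|\Psi_s-\Psi|\to0$ in probability. So Lemma 4.6, Lemma 4.7 and (4.6) give, as $j\to\infty$,
$$\mathbf E[G_j\Psi]\ge c_1(\mathbf E\Psi-2\epsilon)-o(1),\qquad|\mathbf E[(m-K_{*,j})G_j\Psi]|\le C\epsilon\,\mathbf E[G_j\Psi]+o(1).$$

Pass to a subsequence with $K_{*,j}\to K_\epsilon$ and $G_j\to G_\infty$ weakly in $L^2$. The limiting inequalities extend to measurable $\Psi$. They show that $\mathbf P(G_\infty=0)\le2\epsilon$ and that $|m-K_\epsilon|\le C\epsilon$ on $\{G_\infty>0\}$. Thus $m$ is constant.

The same $z$, $t_0$ and $K_{*,j}$ serve any two pairs $(x_1,x_2)$. So the constant does not depend on the pair. Fix it as $K$ by passing to a subsequence along which $\mathbf E\Gamma(0,\lfloor\delta^{-2}\rfloor)$ converges.

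Now let $\varphi=\mathbf E\exp(i\sum_j\xi_j\,\mathcal U(x_j,0))$, where $x_1<\dots<x_k$ and $\sum_j\xi_j=0$. By (2.4) and dominated convergence,
$$\partial_{x_k}\varphi=\frac K2\,\xi_k\sum_{j<k}\xi_j\,\varphi=-\frac K2\xi_k^2\,\varphi.$$
Induction on $k$ identifies Brownian motion of variance $K$. Lemma 2.3 gives $K\in[c,C]$. $\square$

## 5 Proof of Theorem 1.1

Write $A_tf(x)=\max_y[\mathcal L(x,0;y,t)+f(y)]$. Let $W$ be an independent two-sided Brownian motion of variance $K$. By Proposition 4.1, the increments of $A_tW$ have the same law as those of $W$.

**Lemma 5.1.** *In every limit landscape, $\Lambda(a)=a^2/2$.*

*Proof.* Fix $t$, and let $y_*$ be a maximizer for $A_tW(0)$. By (L2) and (2.7), with slopes $\pm L^c$,
$$\mathbf P(|y_*|>L)\le C_te^{-c_tL^{1+c}}.\tag{5.1}$$
Let $M_L$ be the maximum restricted to $|y|\le L$. For complex $p,q$, define
$$\mathsf c_L(p,q)=e^{-(p^2+q^2)L/(2K)}\,\mathbf E\exp\Big(\frac pK(M_L-W(-L))+\frac qK(W(L)-M_L)\Big).$$
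Only the event $M_{L+1}\ne M_L$ contributes to $\mathsf c_{L+1}-\mathsf c_L$. With $R=2+|p|+|q|$, this difference is therefore at most $\exp(C_tR^2L+C_tR^C-c_tL^{1+c})$. So $\mathsf c_L$ converges to an entire function $\mathsf c$ of finite order.

For real $p,q$, Girsanov's theorem gives $\mathsf c(p,q)=\mathbf E\exp(\frac{p-q}KA_tW^{p,q}(0))$. Here $W^{p,q}$ has drift $p$ on the left and drift $q$ on the right. By Brownian invariance,
$$e^{-(p^2+q^2)L/(2K)}\,\mathbf E\exp\Big(\frac pK(A_tW(0)-A_tW(-L))+\frac qK(A_tW(L)-A_tW(0))\Big)=1.$$
Apply Girsanov's theorem here too. The values of $A_tW-W$ at $-L,0,L$ become independent as $L\to\infty$, by (L5). Thus
$$\mathsf c(0,p)\,\mathsf c(p,q)\,\mathsf c(q,0)=1.$$
Taking $p=q$ shows that $\mathsf c(\cdot,0)$ has no complex zeros. By Hadamard's theorem, there is a polynomial $\psi_t$ with
$$\mathsf c(p,q)=e^{\psi_t(p)-\psi_t(q)}.\tag{5.2}$$

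Differentiating at $p=q$ shows that $J_t(p)=\mathbf EA_tW^{p,p}(0)$ equals $K\psi_t'(p)$. By (L2), Jensen's inequality, and (2.7) around $t\Lambda'(p)$, for every $a>0$,
$$|J_t(p)-t\Lambda(p)|\le C/a+Ct\,[\Lambda(p+a)+\Lambda(p-a)-2\Lambda(p)].\tag{5.3}$$
So the polynomials $J_t/t$ have bounded degree and converge to $\Lambda$. Hence $\Lambda$ is a polynomial.

By Lemma 3.2, $s_k=2^{7k/2}\varpi_\theta(2^{-k})\to\infty$. Call $k$ a record if $s_k\ge s_i$ for all $k_0\le i\le k$. Along records, with $\delta=2^{-k}$, every limit $\Lambda$ is a convex polynomial of growth $O(|a|^{7/2})$. It is therefore quadratic, and $s_{k+1}/s_k\to2^{3/2}$ along records. So every large $k$ is a record. The growth bound thus holds for every limit. Finally, $\Lambda(0)=\Lambda'(0)=0$ and $\Lambda(1)+\Lambda(-1)=1$. $\square$

Put $\alpha=(K^2/2)^{1/3}$ and $\beta=(2\alpha)^{-1/2}$. Until the final proof, replace $\mathcal L$ by $\alpha^{-1}\mathcal L(x/\beta,s;y/\beta,t)$. Then $K=2$ and $\Lambda(a)=a^2/4$. By (5.3), $J_t-t\Lambda$ is constant. Also $J_t(0)$ is additive in $t$ and is $o(t)$, so it vanishes. Thus $\psi_t(p)=tp^3/24$.

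We compare $\mathcal L$ with the directed landscape $\mathcal L'$, using the following known facts.

- $\mathcal L'$ satisfies (L1), and (L3) at every scale [DOV, Corollary 10.7]. It preserves Brownian motion of variance $2$ up to height shifts [MQR]. It satisfies (L5) by the same resampling argument, as it is the scaling limit of exponential last-passage percolation [DV]. Its tail bounds and shear invariance [DOV] give (5.1) and $J_t(p)=tp^2/4$. So (5.2) holds for it with the same $\psi_t$.
- $\mathcal L'(\cdot,0;0,1)$ is the top line $f$ of the parabolic Airy line ensemble. Given the second line $f_2$ and the values of $f$ outside an interval, $f$ is a Brownian bridge of variance $2$ conditioned to stay above $f_2$ [CH].
- On an interval of length $4$, the pair $(f,f_2)$ can be obtained by conditioning another ensemble on nonintersection, an event of probability at least $c$. In that ensemble the two lines are independent Brownian bridges given their endpoints [D, Theorem 1.8]. By stationarity, $c$ does not depend on the location of the interval.

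Let $A,A'$ be the operators of $\mathcal L,\mathcal L'$ over a slab of duration $\epsilon$. With $\gamma=1/100$, put
$$m=\epsilon^{2/3-\gamma},\qquad\rho=\epsilon^{2/3-10\gamma},\qquad d=\epsilon^{1/3-\gamma},\qquad d'=\epsilon^{1/3-6\gamma}.$$
*Negligible* means smaller than every power of $\epsilon$. By (L3), on the profiles used below, $A$ and $A'$ change heights by at most $d$ and use only displacements of at most $m/4$, outside an event of probability $e^{-\epsilon^{-c}}$. We restrict them to such displacements.

**Lemma 5.2.** *Let $B$ be a Brownian bridge on $[0,\rho]$ with $|B(\rho)-B(0)|\le\sqrt\rho\log(1/\epsilon)$. The laws of $AB$ and $A'B$ on $[2m,\rho-2m]$ are at negligible total variation distance.*

*Proof.* Let $\phi$ be a function, bounded by one, of the increments of $AW$ on this interval. Put $\xi=AW(2m)-W(m)$ and $\eta=W(\rho-m)-AW(\rho-2m)$.

By (L5), the variables $W(m)-AW(0)$ and $AW(\rho)-W(\rho-m)$ are independent of each other and of $(\phi,\xi,\eta)$, up to an error $e^{-\epsilon^{-c}}$. Adding them to $\xi$ and $\eta$ gives increments of $AW$, whose joint law with $\phi$ is known.

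Suppose that $mk^2\le\log^3(1/\epsilon)$. By (5.2), and (5.1) at the scale of the slab, the characteristic functions of these two variables at $k$ are $e^{-mk^2\pm i\epsilon k^3/3}+O(e^{-\epsilon^{-c}})$. We may divide by them. So $\mathbf E[\phi e^{ik\xi+il\eta}]$ is the same for $A$ and $A'$ up to $O(e^{-\epsilon^{-c}})$, uniformly in $\phi$ and in such $k,l$.

Now add the independent Gaussians $W(m)-W(0)$ and $W(\rho)-W(\rho-m)$ to $\xi$ and $\eta$. This multiplies the transform by $e^{-m(k^2+l^2)}$. By Fourier inversion, the joint densities, tested against $\phi$, differ by $O(e^{-c\log^3(1/\epsilon)})$. Conditioning on $W(\rho)-W(0)$ costs a factor of at most $e^{C\log^2(1/\epsilon)}$. $\square$

**Proposition 5.3.** *For every $t>0$, $\mathcal L(\cdot,0;0,t)$ has the law of $\mathcal L'(\cdot,0;0,t)$.*

*Proof.* By rescaling, take $t=1$. Let $g$ be Lipschitz and tend to $-\infty$ linearly. The laws of $\max_x[g(x)+\mathcal L(x,0;0,1)]$ for such $g$ determine the law of the profile.

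Use $\mathcal L$ up to time $s$ and $\mathcal L'$ afterwards, and increase $s$ from $0$ to $1-r_0$ in steps of $\epsilon$. Put
$$b(y)=\max_x[g(x)+\mathcal L(x,0;y,s)],\qquad f=\mathcal L'(\cdot,s+\epsilon;0,1).$$
It suffices to show that, for each fixed $r_0>0$ and uniformly in $s$,
$$\int_{-C}^C\big|\mathbf P(Af\le z-b)-\mathbf P(A'f\le z-b)\big|\,dz=o(\epsilon).\tag{5.4}$$
We then sum the steps and let $r_0\to0$.

By (L1), the increments of $b$ lie between those of two sub-Gaussian processes with bounded slopes. Condition on $b$ and write $V=z-b$. Up to negligible events, only $|y|\le\epsilon^{-\gamma}$ matters. There $f-f_2\le\epsilon^{-\gamma}$, and $f,f_2,V$ oscillate by at most $\sqrt\ell\log(1/\epsilon)$ on intervals of any length $\ell\in[\epsilon,\rho]$.

*Step 1: near contacts are few.* Let $D\in\{d,d'\}$. Consider a grid of mesh at least $D^2\epsilon^{-\gamma}$ in a unit interval. We claim that the following event is negligible: $f\le V+3D$ at all grid points, and $f\ge V-3D$ at more than $\epsilon^{-\gamma}$ of them.

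By [D], we may take $f$ to be a free bridge. Reveal its values in order. Each new value is Gaussian, with standard deviation at least $cD\epsilon^{-\gamma/2}$. Either its chance to land in $[V-3D,V+3D]$ is negligible, or it is at most twice the chance to land in $(V+3D,V+9D]$. So the number of near contacts before the first overshoot has a geometric tail, up to a negligible error. This proves the claim.

Average over the offset of the grid. On $\{f\le V+3d\}$, the set $\mathcal N=\{|f-V|\le3d\}$ has measure at most $C\epsilon^{2/3-5\gamma}$, outside a negligible event.

*Step 2: inserting gaps.* Take $100$ grids of mesh $\rho$. Their offsets are independent and uniform on disjoint intervals whose lengths and mutual distances, modulo $\rho$, are of order $\rho$. Let $Z_i$ be the $2m$-neighborhood of grid $i$, and let $Z_0$ be the rest of the line. Let $\chi_i$ be the indicator that $Af\le V$ on $Z_i$.

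If $\chi_0\prod_{i\ge1}(1-\chi_i)=1$, then $f\le V+3d$ and every grid meets $\mathcal N$. By Step 1, this has probability $O(\epsilon^5)$. The same holds for $A'$. Expand the product. To prove (5.4), it remains to treat the terms $\chi_0\prod_{i\in S}\chi_i$ in which $S$ omits some grid.

*Step 3: comparing the cells.* Condition on $f_2$ and on the values of $f$ on an omitted grid. By the Gibbs property and (L5), the constraints in its cells are independent up to a negligible error.

If $f>V+d'$ at some grid point, the constraint fails for both operators. A cell whose left endpoint has $f<V-d'$ imposes no constraint. In a cell whose left endpoint has $f-f_2>d'$, the conditioning to avoid $f_2$ is negligible, and Lemma 5.2 applies.

So the difference between $A$ and $A'$ is bounded, up to a negligible error, by the probability of the following event $\mathcal B$:
$$f\le V+d'\text{ on the grid},\qquad f(x)\ge V(x)-d'\ \text{ and }\ f(x)-f_2(x)\le d'\ \text{ at some grid point }x.$$

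*Step 4: bounding $\mathcal B$.* Fix a unit interval, and use the independent bridges of [D] on the concentric interval of length $4$. Condition on $f(x)$. The chance that $0\le f(x)-f_2(x)\le d'$ is at most $Cd'$. Given both values, the chance of nonintersection is at most $C(d'\epsilon^{-\gamma})^2$.

Nonintersection is increasing in $f$, while the constraint $f\le V+d'$ is decreasing. By Harris's inequality for the bridge, the contribution of $x$ is at most
$$Cd'^3\epsilon^{-2\gamma}\,\mathbf P\big(f(x)\ge V(x)-d',\ f\le V+d'\text{ on the grid in the unit interval}\big).$$
Split the grid into $O(\epsilon^{-3\gamma})$ subgrids and use Step 1. At most $C\epsilon^{-4\gamma}$ of these events occur at once. They require $z$ to be within $d'$ of the maximum of $f+b$ over this part of the grid. Integrating in $z$ and summing over the unit intervals, we get
$$\int_{-C}^C\mathbf P(\mathcal B)\,dz\le Cd'^4\epsilon^{-7\gamma}=C\epsilon^{4/3-31\gamma}=o(\epsilon).$$
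This proves (5.4). $\square$

*Proof of Theorem 1.1.* Choose $\theta$ with $\lambda'(\theta)=v=(1+u)/(1-u)$. Define $\delta_n$ by $\tau=n(1-u)/2$. Let $a_n$ be the standard deviation of $\delta_n^{-1}\mathcal L^{\delta_n}(0,0;0,1)$ divided by that of $\mathcal A_2(0)$.

Return to the original normalization. By Proposition 5.3 and the symmetry in (L1), every limit landscape satisfies
$$\mathcal L(0,0;\cdot/\beta,1)\overset{d}=\alpha\big(\mathcal A_2(\cdot)-(\cdot)^2\big),\qquad\mathcal L(0,0;0,t)\overset d=\alpha t^{1/3}\mathcal A_2(0),$$
with $\alpha\in[c,C]$ and $\beta=(2\alpha)^{-1/2}$. By the moment bounds, $\delta_na_n\to\alpha$ and $a_{\lfloor tn\rfloor}/a_n\to t^{1/3}$ along the corresponding subsequence. The second limit does not depend on the subsequence. So $a_n$ is regularly varying with index $1/3$. Also $a_n\asymp1/\delta_n$, which is of order $n^{1/3}$ when $\varpi_\theta(\delta)\asymp\delta^2$.

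The event $S_n=un+y$ means a visit to the vertex
$$(k,N)=\Big(\frac{n(1+u)+y}2,\ \frac{n(1-u)-y}2\Big).$$
Its probability is within a factor $\kappa$ of $P_{0,N+1}(0,k)$. Take
$$y=b_nx,\qquad b_n=\frac{2\sqrt{2\delta_na_n}}{(1+v)\,\delta_n^2}\asymp a_n^2.$$
In rescaled coordinates this vertex tends to $(x/\beta,1)$. Here we used $\delta^{-2}/\tau=\varpi_\theta(\delta)/\delta\to0$.

At $x=0$, the centering $\theta k-\lambda(\theta)N$ identifies
$$I(u)=\theta\frac{1+u}2-\lambda(\theta)\frac{1-u}2=\sup_{\theta'}\Big[\theta'\frac{1+u}2-\lambda(\theta')\frac{1-u}2\Big].$$
Since $\lambda$ is strictly convex, $I$ is differentiable, with $I'(u)=(\theta+\lambda(\theta))/2$. So the centering equals $nI(u)+I'(u)y$ for every $y$.

The last statement of Proposition 3.4 now gives (1.1) along the subsequence. Every subsequence has a further subsequence of this kind, so the theorem follows. $\square$
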